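\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\y}{\mathbf{y}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Dcal}{\mathcal{D}}

\title{The three-dimensional polymer at the theta point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuous-time random walk on $\Z^3$ with a weak three-body self-repulsion and a two-body self-attraction. We prove that the attraction can be tuned to a theta point at which the polymer of fixed length $T$ is ideal. Its partition function is asymptotic to a pure exponential, its mean-square displacement is asymptotically linear in $T$, its endpoint obeys a Gaussian local limit theorem, and the rescaled path converges in $L^p$ to Brownian motion. The proof is a self-contained renormalisation group analysis which acts on paths rather than on fields. Its main tool is a localisation operator which approximates a functional of paths by a polynomial in the local times.
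\end{abstract}

\section{Introduction and main results}

A long polymer swells in a good solvent and collapses in a poor one. Flory \cite{Flory} predicted that at one intermediate temperature, the theta point, a three-dimensional polymer has the large-scale statistics of a random walk. De Gennes \cite{deGennes} identified this as a tricritical point with upper critical dimension three; see \cite{Duplantier} for the resulting predictions. The two-body interaction is relevant and must be cancelled exactly, while the three-body interaction is marginal. The attraction also destroys the submultiplicativity that underlies the theory of self-avoiding walk in high dimensions \cite{HS,DMPS}.

The closest earlier result is due to Bauerschmidt, Lohmann and Slade \cite{BLS}. They adapted the supersymmetric renormalisation group of Brydges and Slade \cite{BS2,BS5,BBS} to construct a tricritical point for the model studied here, and proved that the two-point function decays there as $|x|^{-1}$. That function is an integral over all lengths, and it does not determine the size of a polymer of given length.

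We prove Flory's prediction at fixed length, for weak coupling. To our knowledge, neither the size exponent nor a scaling limit was previously known at this theta point. We work directly with paths. Positivity of the path measure makes the Harnack inequality available, and one weighted supremum norm then controls both small and large densities.

The architecture of the proof is borrowed. The coordinates $(I,K)$ and the distinction between small and large sets come from \cite{BY,BS5}. Our operator $\Loc$ is modelled on that of \cite{BS2}, which is defined by duality with polynomial test functions. Conditional expectations were used in place of a covariance decomposition by Shen \cite{Shen}, and small sets are reblocked to single blocks in \cite{AKM}. Wick powers of local times go back to Dynkin \cite{Dynkin}. Complex killing rates were used to reach fixed length for a hierarchical walk in \cite{BI}. No theorem from these papers is assumed.

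Section~1 gives the definitions and states the theorem and the four propositions on which it rests. These are proved in Sections~\ref{sec:loc}--\ref{sec:last}, which end with the proof of the theorem. Two lemmas on local times are used throughout, and their proofs are postponed to Section~\ref{sec:local}.

\subsection{The model and the main theorem}

Let $\omega$ be the continuous-time simple random walk on $\Z^3$ started at $0$, with generator $\Delta f(x)=\sum_{|e|=1}(f(x+e)-f(x))$. Let $\ell_x$ be the time it spends at $x$ during $[0,T]$. For $a>0$ and $g\in\R$, define
\begin{equation}
 c_T=E\Big[e^{-\sum_x(a\ell_x^3+g\ell_x^2)}\Big],\qquad
 \mathbf E_T F=\frac1{c_T}E\Big[F\,e^{-\sum_x(a\ell_x^3+g\ell_x^2)}\Big],
\end{equation}
and let $\mathbf P_T$ be the corresponding probability. We write $C=(-\Delta)^{-1}$ and $C_0=C(0,0)$.

\begin{theorem}\label{thm:main}
For every sufficiently small $a>0$ there are $g_\theta=-6C_0a+O(a^{4/3})$, $\nu_\theta\in\R$, $c>0$, and constants $A_\theta,D_\theta=1+O(a^{1/3})$, such that the following hold for $g=g_\theta$ as $T\to\infty$.

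\noindent(i) $c_T=A_\theta e^{\nu_\theta T}\big(1+O((\log T)^{-c})\big)$.

\noindent(ii) For each integer $p\ge1$,
\[
 \mathbf E_T|\omega(T)|^{2p}=\frac{(2p+1)!}{p!}(D_\theta T)^p\big(1+O((\log T)^{-c})\big).
\]
(iii) Uniformly for $x/\sqrt T$ in compact subsets of $\R^3\setminus\{0\}$,
\[
 \mathbf P_T(\omega(T)=x)\sim(4\pi D_\theta T)^{-3/2}e^{-|x|^2/4D_\theta T}.
\]
(iv) Under $\mathbf P_T$, the path $s\mapsto(D_\theta T)^{-1/2}\omega(sT)$ converges in law to Brownian motion with generator $\Delta$, in $L^p([0,1],\R^3)$ for every $p\in[1,\infty)$.
\end{theorem}

Thus the exponents are $\gamma=1$ and $\nu=\frac12$, with no logarithmic factors. We do not prove tightness in the uniform topology, and we make no claim about $g\ne g_\theta$.

\subsection{Strands and resampling}

Let $\pi_{u,v}$ be the measure on paths from $u$ to $v$ which gives weight $\prod_ie^{-6t_i}dt_i$ to a nearest-neighbour walk with holding times $t_i$. Its mass is $C(u,v)$. Its restriction $\pi^Y_{u,v}$ to paths in $Y\subset\Z^3$ has mass $C_Y(u,v)$, the Dirichlet Green function. We put $H_Y=C-C_Y$.

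Fix points $\y=(y_0,\dots,y_m)$, called \emph{pins}, and let $C(\y)=\prod_iC(y_{i-1},y_i)$. Let $\EE$ be expectation for $m$ independent paths with laws $\pi_{y_{i-1},y_i}/C(y_{i-1},y_i)$. Local times $\ell_x$ and the duration $T$ now refer to all the paths together. We write $\ell(Y)=\sum_{x\in Y}\ell_x$, and $\#Y$ for the number of pins in $Y$, with multiplicity.

The \emph{strands} in $Y$ are the maximal pieces of the paths that lie in $Y$. We record neither their order nor their orientation, but we do record which of their ends are ends of a path. A strand with such an end is \emph{pinned}. The others are \emph{free}, and their endpoints are adjacent to $Y^c$. A functional is \emph{supported in} $Y$ if it depends only on the strands in $Y$.

Let $E_Y$ be the average obtained by independently replacing each strand in $Y$, with endpoints $u,v$, by a sample from $\pi^Y_{u,v}/C_Y(u,v)$. Let $P_Y$ be the corresponding probability. Thus $E_{\Z^3}=\EE$. By the product form of $\pi$,
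\begin{equation}\label{e:tower}
 E_{Y'}E_Y=E_{Y'}\quad(Y\subset Y'),\qquad
 E_Y(FF')=F\,E_YF'\quad(F\text{ supported in }Y^c).
\end{equation}

Let $L$ be a large odd integer. The $j$-\emph{blocks} are the cubes of side $L^j$ centred at $L^j\Z^3$. We write $B$ for a $j$-block and $\bar B$ for a $(j+1)$-block, and put
\[
 \tau_B=L^{-2j}\ell(B),\qquad\tau_{\bar B}=L^{-2(j+1)}\ell(\bar B).
\]
A \emph{region} $X$ is a finite union of blocks of one scale. The number of its blocks is $|X|$, and $X^{(k)}$ is obtained by adding $k$ layers of blocks of that scale, so that $|B^{(k)}|=(2k+1)^3$. We set
\[
 X^\circ=X^{(4)},\qquad X^+=X^{(5)},\qquad X^*=X^{(6)}.
\]
Connectedness of regions refers to the graph in which $B,B'$ are joined when $B^*\cap B'^*\ne\varnothing$.

Four parameters are chosen large, in the order $L$, $A$, $1/\epsilon$, $h$. The constant implied by $\lesssim$ is independent of all four. The constants $M$, $c$, and those implied by $\prec$, may depend on $L$. Constants in $O(\cdot)$ may also depend on $A,\epsilon$, and $o(1)$ refers to $h\to\infty$. No constant depends on $j$, but all may depend on a moment exponent $p$. We use the Harnack inequality, the difference estimates for harmonic functions, and $C(0,x)=(4\pi|x|)^{-1}+O(|x|^{-3})$; see \cite[Chapters~4 and~6]{LL}.

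\begin{lemma}\label{lem:pot}
(i) The mean local time $n^Y_{u,v}(x)=C_Y(u,x)C_Y(x,v)/C_Y(u,v)$ of a strand obeys
\[
 n^Y_{u,v}(x)\lesssim\big(1+\dist(x,\{u,v\}\cup Y^c)\big)^{-1}.
\]
Also, $0\le H_Y(x,x')\lesssim1/\dist(x,Y^c)$.

\noindent(ii) If $B^{(1)}\subset Y$, the contribution $\tau$ of one strand to $\tau_B$ obeys $E_Y\tau^p\lesssim E_Y\tau\lesssim1$. Moreover, $E_Y\tau_B^p\lesssim E_Y\tau_B+(E_Y\tau_B)^p$.

\noindent(iii) Let $k\le3$, $B\subset\bar B^{(k)}$ and $\bar B^{(k+1)}\subset Y$. Then
\[
 E_Y\tau_B\lesssim L^{-1}E_Y\tau_{\bar B}+\#\bar B^{(k+1)},\qquad
 L^{-1}E_Y\tau_{\bar B}\lesssim E_Y\tau_B+\#\bar B^{(k+1)}.
\]
\end{lemma}

We measure the density of paths near a region $Y$ by
\begin{equation}
 N(Y)=\max_{B\subset Y}E_{Y^\circ}\tau_B+\#Y^*,
\end{equation}
and we use the two weights
\begin{equation}
 w(N)=\frac{N+N^4}{h^4}\wedge1,\qquad
 \bar w(N)=\Big(\frac{N\wedge1}{h^2}+\frac{N^3}{h^3}\Big)\wedge1 .
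\end{equation}
Note that $w\lesssim\bar w$. The parameter $h$ will be the density at which the three-body energy of a block is of order one.

\subsection{Local polynomials}

Define Wick powers by $\exp(t\ell_x/(1+tC_0))=\sum_kt^k\wick{\ell_x^k}/k!$, so that
\[
 \wick{\ell}=\ell,\qquad\wick{\ell^2}=\ell^2-2C_0\ell,\qquad
 \wick{\ell^3}=\ell^3-6C_0\ell^2+6C_0^2\ell .
\]
Kac's formula states that $\int\ell_x^k\,d\pi^Y_{u,v}=k!\,C_Y(u,x)C_Y(x,x)^{k-1}C_Y(x,v)$. Let $n_i$ be the mean local times at $x$ of the strands in $Y$, and let $H=H_Y(x,x)$. Then, as power series,
\begin{equation}\label{e:gen}
 E_Y\exp\Big(\frac{t\ell_x}{1+tC_0}\Big)=\prod_i\Big(1+\frac{n_it}{1+tH}\Big).
\end{equation}
In terms of the elementary symmetric polynomials $e_k$ of the $n_i$,
\begin{equation}\label{e:wick}
 E_Y\wick{\ell_x^2}=2(e_2-He_1),\qquad E_Y\wick{\ell_x^3}=6(e_3-2He_2+H^2e_1).
\end{equation}

For $j\ge1$, let $Q_j(x)$ be the cube of radius $L^{j-1}$ centred at $x$, and let $P_{k,j}(x)=E_{Q_j(x)}\wick{\ell_x^k}$. We make one exception: if $\#Q_j(x)\ge2$, then $P_{k,j}(x)$ is defined by \eqref{e:wick} using only the free strands. Let $n_j(x)$ be the sum of the mean local times at $x$ of the free strands in $Q_j(x)$. For a union $X$ of $(j-1)$-blocks $B'$, define the truncated time
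\[
 \Theta(X)=\sum_{B'\subset X}\big(L^{-2j}\ell(B')\wedge h^{9/8}\big).
\]
At scale $0$ we put $P_{k,0}(x)=\wick{\ell_x^k}$, $n_0(x)=\ell_x$ and $\Theta(X)=\ell(X)$. Complex coupling constants $V=(a,g,\nu)$ at scale $j$ define
\begin{equation}
 V(X)=\sum_{x\in X}\big(aP_{3,j}(x)+gL^{-j}P_{2,j}(x)\big)+\nu\Theta(X),\qquad I(X)=e^{-V(X)}.
\end{equation}
We also put $W(X)=h^{-3}\sum_{x\in X}n_j(x)^3$. The domain $\Dcal$ is given by
\begin{equation}
 |ah^3-1|\le\tfrac12,\qquad|g|\le h^{-3},\qquad|\nu|\le h^{-5/4}.
\end{equation}
We write $V_+,I_+,W_+$ for the same objects at scale $j+1$, with parameter $h_+\in[h,1.1h]$ and with
\begin{equation}\label{e:Vplus}
 a_+=a-\alpha_3,\qquad g_+=L(g-\alpha_2),\qquad\nu_+=L^2(\nu-\alpha_1),\qquad|\alpha_k|\le h^{-4}.
\end{equation}
For a $j$-block $B$, both $V(B)$ and $V_+(B)$ are defined and are supported in $B^{(1)}$.

\begin{lemma}\label{lem:V}
Let $V\in\Dcal$, $\#B^*\le3$ and $Y\supset B^{(2)}$. Put $N=E_Y\tau_B+\#B^*$ and $\bar N=N\vee1$, and let $p\ge1$. Items (i)--(iii) hold as stated, and also with the objects of scale $j+1$ evaluated on the same $B$.

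\noindent(i) $\re(V(B)-\nu\Theta(B))\ge\frac14W(B)-Mh^{-3}$, and $|I(B)|\le\exp(Mh^{-1/8}-\frac18W(B))$. If $\#B^*=0$ then $|V(B)-\nu\Theta(B)|\prec W(B)+h^{-3}$.

\noindent(ii) $P_Y\big(W(B)<(N/3h)^3\big)\prec N^{-p}$.

\noindent(iii) Under $E_Y$, the variables $h^3W(B)$ and $L^{(k-3)j}\sum_{x\in B}P_{k,j}(x)$, $k=2,3$, have absolute $p$th moments $\prec(N\wedge1)\bar N^{3p}$.

\noindent(iv) $E_Y|I(B)-I_+(B)|^2\prec h^{-1/2}w(N)$. If $N\le h$, then
\begin{gather*}
 E_Y|V_+(B)-V(B)|^p\prec(N\wedge1)(h^{-3}\bar N^{5/2})^p,\\
 E_Y\big[\tau_B^p;\ \tau_B>h^{9/8}\big]\prec(N\wedge1)h^{-10p}.
\end{gather*}
\end{lemma}

\subsection{The operator Loc}

Let $F$ be supported in a finite set $Y$. For paths $\omega_1,\dots,\omega_k$, let
\[
 F^{[k]}(\omega_1,\dots,\omega_k)=\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}F((\omega_i)_{i\in S}).
\]
A \emph{test function of order} $k\ge1$ is a function $\Gamma$ of $2k$ lattice points which agrees on $Y^{2k}$ with $C^{\otimes2k}\sigma$, for some $\sigma$ with finite support in $(Y^c)^{2k}$. We define
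\begin{equation}\label{e:pair}
 \pair{F,\Gamma}=\sum_{u_1,v_1,\dots,u_k,v_k}\sigma(u_1,v_1,\dots,u_k,v_k)\int F^{[k]}\,d\pi_{u_1,v_1}\cdots d\pi_{u_k,v_k}.
\end{equation}
We show in Section~\ref{sec:loc} that this is independent of $\sigma$, and that functions harmonic in each variable near $Y$ are test functions. By \eqref{e:tower}, the pairing is unchanged when $F$ is replaced by $E_{Y'}F$ with $Y'\subset Y$. By \eqref{e:gen},
\begin{equation}\label{e:pairwick}
 \pair{\wick{\ell_x^l},\Gamma}=k!\,\delta_{k,l}\,\Gamma(x,\dots,x).
\end{equation}
Let $\Pi$ consist of the polynomial test functions, harmonic in each variable, whose order plus degree is at most $3$. Let $\Delta\tau_B=\sum_{B'\sim B}(\tau_{B'}-\tau_B)$, where the sum is over the six neighbouring blocks.

\begin{prop}\label{prop:loc}
Let $B\subset\bar B$, $U=\bar B^{(2)}$ and $N'=E_U\tau_{\bar B}$.

\noindent(i) Suppose $\#U=0$. Let $F$ be supported in $B^*$ and invariant under the symmetries of the cube $B$, with $|F|\le N(B)+N(B)^4$. There is a unique polynomial
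\[
 \Loc F=\sum_{k=1}^3\alpha_kL^{(k-3)j}\sum_{x\in B}\wick{\ell_x^k}+\zeta\,\Delta\tau_B
\]
such that $\pair{F-\Loc F,\Gamma}=0$ for all $\Gamma\in\Pi$. It obeys $|\alpha_k|,|\zeta|\lesssim1$ and
\begin{equation}\label{e:contr}
 |E_{B^\circ}\Loc F|\lesssim N(B)+N(B)^4,\qquad
 |E_U(F-\Loc F)|\lesssim L^{-4}(N'+N'^4).
\end{equation}
(ii) Suppose that $U$ contains exactly one pin $y$, and $y\in B$. Let $F$ be supported in $B^{(12)}$, with $|F|\le\sum_{B'\subset B^*}N(B')^4$. There is a number $\Loc_yF$, linear in $F$, with
\[
 |\Loc_yF|\lesssim1,\qquad|E_UF-\Loc_yF|\lesssim L^{-1}(1+N')^4 .
\]
\end{prop}

\subsection{The renormalisation group map}

The pins are \emph{separated at scale} $j$ if their mutual $\ell^\infty$ distances are at least $20L^j$. We allow pins that are not separated only when $m\le2$. Let $S_j=10^{4l}$, where $l$ is the number of scales in $\{1,\dots,j\}$ at which they are not separated. If $L\ge10^{24}$ and $d$ is the least distance between two pins, then
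\begin{equation}\label{e:S}
 S_j^3\prec1+\big(L^j/(1+d)\big)^{1/2}.
\end{equation}

An \emph{activity} assigns to each connected region $Y$ at scale $j$ a functional $K(Y)$ supported in $Y^*$. We set
\begin{equation}
 I\circ K=\sum_XI(\Z^3\setminus X^+)\,K(X),\qquad K(X)=\prod_{Y\text{ component of }X}K(Y),
\end{equation}
where the sum is over all regions, including the empty one. We call $K$ \emph{small} if
\begin{equation}\label{e:small}
 A^{|Y|}|K(Y)|\le
 \begin{cases}
 \epsilon\,w(N(Y))&\text{if }\#Y^*=0,\\
 \epsilon^{1/2}w(N(Y))&\text{if $\#Y^*>0$ and the pins are separated at scale $j$},\\
 S_j^{\#Y^*}&\text{otherwise},
 \end{cases}
\end{equation}
and if, in the first two cases, $K(Y)$ depends only on the pins in $Y^*$ and is covariant under the symmetries of the block lattice. We call $K$ \emph{weakly small} if it obeys \eqref{e:small} with $\epsilon^{1/4}\bar w(N(Y))$ in the first two cases.

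\begin{prop}\label{prop:step}
Let $V\in\Dcal$ and let $K$ be small at scale $j$. Define $V_+$ by \eqref{e:Vplus}, with the coefficients $\alpha_k$ of $\Loc K(B)$ in the absence of pins. There are numbers $\gamma(y_i)$ with $|\gamma(y_i)|\le h^{-4}$, and an activity $\tilde K$ at scale $j+1$, such that
\begin{equation}\label{e:step}
 I\circ K=(I_+\circ\tilde K)\prod_{i=0}^m(1+\gamma(y_i)).
\end{equation}
The activity $K_+(U)=E_{U^\circ}\tilde K(U)$ is small, and $E_{U^\circ}|\tilde K(U)|$ is weakly small. The construction preserves reality, and continuous or analytic dependence on parameters.
\end{prop}

We iterate this map from $K_0=0$, with $a_0$ equal to the $a$ of Theorem~\ref{thm:main}, and with
\begin{equation}
 h_j^3=a_0^{-1}+\beta j,\qquad\beta=\frac{33}{4\pi^2}\log L .
\end{equation}
Let $\lambda_j(y)$ be the product of the factors $1+\gamma(y)$ from the first $j$ steps. For separated pins it depends only on $y$ modulo $L^j\Z^3$, and on whether $y$ is an end pin or an interior pin.

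\begin{prop}\label{prop:flow}
There are real $g_0,\nu_0=O(a_0^{4/3})$, and $z_j>0$ with $z_0=1$, with the following properties. The radii $\rho_j=h_j^{-5/4}/(2z_jL^{2j})$ obey $\frac12\le L^2\rho_{j+1}/\rho_j\le2$. For $|\mu|<\rho_j$, the flow started at $(a_0,g_0,\nu_0+\mu)$ remains in $\Dcal$ up to scale $j$, is analytic in $\mu$, and
\begin{equation}\label{e:nuj}
 \nu_j=z_jL^{2j}\mu+O(h_j^{-4}).
\end{equation}
For separated pins, $\lambda_j(y)=\lambda_\infty(y)+O(h_j^{-1})$, where $\lambda_\infty(y)=1+O(a_0^{1/3})$ is real and independent of $\mu$.
\end{prop}

The flow is stopped when $|\nu_j|$ is of order $h_j^{-5/4}$. The remaining integral is then controlled by the next proposition, even when $\nu_j$ is imaginary. Its constants may depend on $m$.

\begin{prop}\label{prop:last}
Let $j\ge1$, let $K$ be weakly small, and let $V\in\Dcal$ with $|\nu|\ge L^{-4}h^{-5/4}$ and $\re\nu>-h^{-7/2}$. Put
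\[
 \xi=\lceil h^{5/8}\rceil L^j,\qquad\mu'=(\nu+h^{-7/2})L^{-2j}.
\]
There is a number $\Phi(V,K)$, analytic in any parameter on which $V,K$ depend analytically, such that:

\noindent(i) If $V$ is real, then $\Phi=\EE(I\circ K)$, and the sum and integral converge absolutely.

\noindent(ii) $|\Phi|\prec S_j^3e^{-c\diam(\y)/\xi}$.

\noindent(iii) If the pins are separated at scale $j$, then $|\Phi-\EE e^{-\mu'T}|\prec h^{-1/32}e^{-c\diam(\y)/\xi}$.
\end{prop}

\section{The operator Loc}\label{sec:loc}

\subsection{A resolvent identity}

Let $Y\subset U$ with $Y$ finite. The complex measures on finite families of strands in $Y$ form a commutative algebra $\mathcal M$. The product is superposition, and the unit is the point mass on the empty family. Let $\CC_U(u,v)\in\mathcal M$ be the image of $\pi^U_{u,v}$. Matrix products and inverses below are taken over $Y$, and the subscript $U$ is omitted when $U=\Z^3$. Let $H=H_U$ and
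\[
 \TT_U=C_U^{-1}(\CC_U-C_U)C_U^{-1}.
\]
Decomposition at the first and last visits to $Y$ gives, for $u,v\in U\setminus Y$ and $y\in Y$,
\begin{equation}\label{e:firstlast}
\begin{split}
 \CC_U(u,v)&=C_U(u,v)+C_U(u,\cdot)\TT_UC_U(\cdot,v),\\
 \CC_U(y,v)&=\CC_U(y,\cdot)C_U^{-1}C_U(\cdot,v).
\end{split}
\end{equation}
Hence \eqref{e:pair} is the integral of $F$ against $\sum\Gamma(x_1,x_1',\dots,x_k,x_k')\prod_i\TT(x_i,x_i')$. In particular it does not depend on $\sigma$.

Let $R(x,x')$ be the total weight of the excursions from $x\in Y$ to $x'\in Y$ which avoid $Y$ and leave $U$. Decomposition at the first such excursion gives $\CC=\CC_U(1+R\CC)$. Taking total masses gives $R=C_U^{-1}-C^{-1}$, so $RC=C_U^{-1}H$. Since $\CC C^{-1}=1+C\TT$, we obtain
\begin{equation}\label{e:resolvent}
 \CC C^{-1}=\CC_UC_U^{-1}(1+H\TT),\qquad\TT=\TT_U(1+H\TT).
\end{equation}
The second identity follows from the first because $\CC_UC_U^{-1}=1+C_U\TT_U$. The first also holds when the initial end of the path is pinned.

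\subsection{Existence and contraction: Proof of Proposition~\ref{prop:loc}}

Take $Y=B^{(12)}$ and $\mathsf N=\sum_{B'\subset B^*}E_{B'^\circ}\tau_{B'}$. Since $\mathsf N$ is additive over strands, the total variation norm with weight $(1+\mathsf N)^4$ is submultiplicative on $\mathcal M$. By Jensen's inequality and Lemma~\ref{lem:pot}(ii), $\|\CC(u,v)\|\lesssim C(u,v)$.

Let $f$ be harmonic on $B^{(16)}$, with scalar or $\mathcal M$ values, and let $\|f\|$ be its supremum there. Choose $\chi$ equal to $1$ on $B^{(13)}$ and $0$ outside $B^{(14)}$, with $|\nabla^k\chi|\lesssim L^{-kj}$ for $k\le2$. Then $\sigma=-\Delta(\chi f)$ vanishes on $Y$, $C\sigma=f$ on $Y$, and $\sigma$ is $\lesssim L^{-2j}\|f\|$ pointwise. Summing \eqref{e:firstlast} for $U=\Z^3$ against $\sigma$ gives
\begin{equation}\label{e:Tbd}
 \|f\TT f'\|\lesssim L^j\|f\|\,\|f'\|,\qquad\|\CC(y,\cdot)C^{-1}f\|\lesssim\|f\| .
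\end{equation}
We can apply the same cutoff in each variable of a separately harmonic $\Gamma$ of order $k$. With an absolute constant $M_0$, this gives
\begin{equation}\label{e:pairbd}
 |\pair{F,\Gamma}|\le(M_0L^j)^k\|\Gamma\|\qquad\text{if }|F|\le(1+\mathsf N)^4 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
\emph{Existence and uniqueness.} Place the origin at the centre of $B$. By symmetry we need only consider invariant elements of $\Pi$. The only invariant harmonic polynomials of degree at most $2$ in one variable are constants. The invariant elements of $\Pi$ are therefore spanned by the constants $1_k$ of orders $k=1,2,3$, and by $x\cdot x'$ of order $1$. By \eqref{e:pairwick},
\[
 \pair{\Loc F,1_k}=k!\,L^{kj}\alpha_k,\qquad
 \pair{\Loc F,x\cdot x'}=\alpha_1L^{-2j}\sum_{x\in B}|x|^2+6L^{3j}\zeta .
\]
This triangular system determines the coefficients, and \eqref{e:pairbd} bounds them. The first estimate in \eqref{e:contr} follows from \eqref{e:wick} and the Harnack inequality.

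\smallskip\noindent\emph{Contraction.} Replace $F$ by $F-E_{B^\circ}\Loc F$. It obeys the same bound up to a constant, vanishes on the empty family, and annihilates $\Pi$. If $N'\ge L$, then $E_U|F|\lesssim(N'/L)^4$ by Lemma~\ref{lem:pot}. We may thus assume $N'\le L$.

The kernel $H$ is separately harmonic and is $\lesssim L^{-j-1}$ on $\bar B^{(1)}$. By \eqref{e:Tbd}, the Neumann series for $(1+H\TT)^{-1}$ converges when $L$ is large. Let $u_i,v_i$ be the endpoints of the strands in $U$, and put $f_i=C_U(u_i,\cdot)/C_U(u_i,v_i)$ and $f_i'=C_U(\cdot,v_i)$. By \eqref{e:firstlast}--\eqref{e:resolvent}, the law under $E_U$ of the strands in $Y$ is
\begin{equation}\label{e:law}
 \prod_i\Big(1+\sum_{n\ge0}f_i\TT(-H\TT)^nf_i'\Big).
\end{equation}
By the Harnack inequality, $\sum_i\sup f_i\sup f_i'\lesssim N'L^{-j-1}$, with suprema over $\bar B^{(1)}$. Collect the terms with $k$ factors $\TT$, and let $l$ count the strands which contribute to such a term. This gives $E_UF=\sum_{k\ge1}\pair{F,\Gamma_k}$, where $\Gamma_k$ is separately harmonic on $\bar B^{(1)}$ and, with $M_1$ absolute,
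\[
 \sup|\Gamma_k|\le(M_1L^{-j-1})^k\sum_{l=1}^k\frac{N'^l}{l!}.
\]
By \eqref{e:pairbd} and $N'\le L$, the terms with $k\ge4$ have sum $\lesssim L^{-4}(N'+N'^4)$.

For $k\le3$, subtract from $\Gamma_k$ its Taylor polynomial of degree $3-k$ at the origin. We form it with centred first and mixed differences, and with the usual three-point second differences. It is then harmonic in each variable, and belongs to $\Pi$. By the difference estimates, the remainder on $B^{(16)}$ is $\lesssim L^{-(4-k)}\sup|\Gamma_k|$. Now \eqref{e:pairbd} gives \eqref{e:contr}.

\smallskip\noindent\emph{One pin.} There are one or two pinned strands in $U$. Let $\Loc_yF$ be the integral of $F$ against the product of that many copies of $\CC(y,\cdot)C^{-1}1$. It is bounded by \eqref{e:Tbd}, and the case $N'\ge L$ again follows from Lemma~\ref{lem:pot}. A pinned strand from $y$ to $v$ contributes the factor
\[
 \CC(y,\cdot)C^{-1}(1+H\TT)^{-1}f,\qquad f=C_U(\cdot,v)/C_U(y,v).
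\]
Here $\|f-1\|\lesssim L^{-1}$, so by \eqref{e:Tbd} this factor differs from $\CC(y,\cdot)C^{-1}1$ by $\lesssim L^{-1}$ in norm. The free strands contribute \eqref{e:law}, which differs from $1$ by $\lesssim N'/L$ when $N'\le L$. This proves (ii).
\end{proof}

\section{The renormalisation group map}

\subsection{Definition of the map}

Let $\alpha_k,\zeta$ be the coefficients of $\Loc K(B)$ in the absence of pins. We use the notation $\Loc K(B)$ for the polynomial with these coefficients on every block. If the pins are separated at scale $j+1$, put
\[
 \gamma(y)=\Loc_y\sum_{B:\,y\in B^*}K(B),
\]
and otherwise put $\gamma=0$. By Proposition~\ref{prop:loc},
\begin{equation}\label{e:coef}
 |\alpha_k|,|\zeta|\lesssim\epsilon A^{-1}h^{-4},\qquad|\gamma|\lesssim\epsilon^{1/2}A^{-1}h^{-4}.
\end{equation}
Let $t_B=\tau_B\wedge h^{9/8}$, and define
\[
 \delta_B(B)=I(B)-I_+(B)+6\zeta t_B,\qquad\delta_{B'}(B)=-\zeta t_B\quad(B'\sim B).
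\]
In $(I\circ K)\prod_i(1+\gamma(y_i))^{-1}$, substitute
\[
 I(B)=I_+(B)+\delta_B(B)+\sum_{B'\sim B}\delta_{B'}(B),\qquad
 \frac1{1+\gamma}=1-\frac\gamma{1+\gamma},
\]
and expand. Each term is indexed by a family of \emph{objects}. An object $o$ has a factor $F_o$, a size $|o|$, and an \emph{image} $\bar o$ which is a region at scale $j+1$. There are three kinds.
\begin{enumerate}
\item A \emph{marked block} $B\not\subset X^+$ has factor $\delta_{B'}(B)$, where $B'=B$ or $B'\sim B$. Its size is $1$, and its image is the $(j+1)$-block containing $B'$.
\item A \emph{marked pin} has factor $-\gamma/(1+\gamma)$ and size $1$. Its image is the $(j+1)$-block containing it.
\item A \emph{component} $Y$ of $X$ has factor $K(Y)$ and size $|Y|$. If $|Y|\ge32$, its image consists of the $(j+1)$-blocks that meet $Y$. If $|Y|=1$ and $\#Y^*>0$, its image is the $(j+1)$-block containing the first pin in $Y^*$. Otherwise we split $K(Y)$ into equal parts indexed by the blocks of $Y$. The image of a part is the $(j+1)$-block containing its index.
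\end{enumerate}

Images are connected, and $F_o$ is supported in $\bar o^{(1)}$. Moreover,
\begin{equation}\label{e:geom}
 |\bar o|\le\max\{1,|o|/2\}.
\end{equation}
To see this for $|Y|\ge32$, traverse a spanning tree of $Y$ in at most $2|Y|$ steps. Any $\lfloor L/12\rfloor$ consecutive blocks lie in at most eight $(j+1)$-blocks. Hence $|\bar o|\le8+16|Y|/\lfloor L/12\rfloor\le|Y|/2$.

For connected $U$, define
\begin{equation}\label{e:Ktilde}
 \tilde K(U)=\sum I_+\big(U^+\setminus(X^+\cup\text{marked blocks})\big)\prod_oF_o ,
\end{equation}
where the sum is over the families whose images have union $U$. There is no constraint between objects whose images lie in different components of the union of all images. The sum over families therefore factorises over these components, which gives \eqref{e:step}. For fixed paths all sums converge absolutely, because a factor vanishes unless the paths visit its support. The required locality and covariance are clear from the definition. Dependence on parameters is preserved because the estimates below are uniform.

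\subsection{Norm estimates: Proof of Proposition~\ref{prop:step}}\label{sec:est}

Write $E=E_{U^\circ}$, $N=N(U)$ and $w_U=w(N)$. Until the last step, assume that $\#U^*=0$ or that the pins are separated at scale $j+1$. Put $\bar\epsilon=\epsilon$ in the first case and $\bar\epsilon=\epsilon^{1/2}$ otherwise. Changing $h$ to $h_+$ costs at most a factor $2$ in the weights, so it suffices to prove
\begin{equation}\label{e:goal}
 A^{|U|}|E\tilde K(U)|\le\tfrac12\bar\epsilon\,w_U .
\end{equation}

\smallskip\noindent\emph{Step 1: several objects, or one large object.} By Jensen's inequality and Lemma~\ref{lem:pot},
\begin{equation}\label{e:wmean}
 E\,w(N(Y))\lesssim|Y|\,w_U\qquad\text{if }Y^*\subset U^{(1)}.
\end{equation}
We claim that every nonempty subfamily of a family in \eqref{e:Ktilde} obeys
\begin{equation}\label{e:family}
 E\prod_o|F_o|^2\le w_U\prod_ot(o)^2,\qquad t(o)=\bar\epsilon\,(M/A)^{|o|}.
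\end{equation}
Suppose first that it has $q\ge1$ marked blocks. At least $q/9^3$ of them have disjoint sets $B^\circ$. Bound all other factors by their suprema, using $|\delta|\le3$, and then resample in these sets. By Lemma~\ref{lem:V}(iv) and \eqref{e:coef}, each gives $E_{B^\circ}|\delta|^2\prec h^{-1/2}w(N(B))$. Apply \eqref{e:wmean} to one weight and bound the others by $1$. This proves \eqref{e:family} for large $h$. If there is no marked block, the factor $w_U$ comes from one component by \eqref{e:wmean}, or from one marked pin, since then $w_U\ge h^{-4}$.

By Lemma~\ref{lem:V}(i), the factor $I_+$ in \eqref{e:Ktilde} is at most $2^{|U|}$. For a family with at least two objects, split it in two and use the Cauchy--Schwarz inequality. The expected absolute value of its term is then at most $2^{|U|}w_U\prod_ot(o)$. By \eqref{e:wmean}, the same holds for a single component.

Let $n=27L^3|U|$, which bounds the number of $j$-blocks in $U^{(1)}$. Since $|U|\le\sum_o|\bar o|$,
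\[
 (2A)^{|U|}\prod_ot(o)\le e^{-n}\prod_o\bar\epsilon\,s(o),\qquad s(o)=M^{|o|}A^{|\bar o|-|o|},
\]
with a new $M$. The number of connected regions containing a given block grows at most exponentially with their size. By \eqref{e:geom}, for large $A$ the sum of $s(o)$ over objects in $U^{(1)}$ is at most $Mn$. The sum over those with $|o|\ge2$ is at most $Mn/A$. The terms under consideration therefore contribute to $A^{|U|}E|\tilde K(U)|$ at most
\begin{equation}\label{e:nonlin}
 e^{-n}\Big(\frac{\bar\epsilon Mn}A+\sum_{l\ge2}\frac{(\bar\epsilon Mn)^l}{l!}\Big)w_U
 \le\Big(\frac MA+M^2\bar\epsilon\Big)\bar\epsilon\,w_U\le\tfrac14\bar\epsilon\,w_U .
\end{equation}

\smallskip\noindent\emph{Step 2: one object of size one.} Now $U=\bar B$. We show that the sum of these terms has expectation $\lesssim L^{-1}\bar\epsilon A^{-1}w_U$, which will complete the proof of \eqref{e:goal}. Let $E'=E_{\bar B^{(2)}}$. Each term has the form $F_oJ_oJ$, where $J=I_+(\bar B^+\setminus\bar B^{(3)})$ and $J_o$ contains the other factors $I_+$. We have $|J|,|J_o|\le2$, and $J$ can be taken out of $E'$.

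Consider first components and marked pins, when $N\ge L$. By Lemma~\ref{lem:pot},
\[
 (E|F_o|^2)^{1/2}\lesssim\bar\epsilon A^{-1}(N/Lh)^4 .
\]
If $N\ge h$, then Lemma~\ref{lem:pot}(iii) and Lemma~\ref{lem:V}(ii) show that $W_+(B')\gtrsim(N/Lh)^3$ for all $B'\subset\bar B$, except with probability $\prec N^{-10}$. At least $L^3/2$ of these blocks occur in $J_o$. Hence $(E|J_o|^2)^{1/2}\lesssim1\wedge(h/N)^4$. There are $\lesssim L^3$ terms, so their total is $\lesssim L^{-1}\bar\epsilon A^{-1}w_U$.

When $N\ge h$, the marked blocks contribute $o(1)=o(1)w_U$, by Lemma~\ref{lem:V}(iv).

There remain the marked blocks when $N\le h$, and the other objects when $N\le L$. In these terms we replace $J_o$ by $1$, $I-I_+$ by $V_+-V$, and $\gamma/(1+\gamma)$ by $\gamma$, and we remove all truncations of time. The error is $o(1)w_U$. Indeed, Lemma~\ref{lem:V} applies with $Y=\bar B^\circ$ to all $B,B'\subset\bar B^{(3)}$, and gives
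\begin{multline*}
 E\,|V_+(B)-V(B)|\,\big(|V(B')|+|V_+(B')|\big)\\
 \prec(N\wedge1)\,h^{-3}\bar N^{5/2}\big(h^{-5/4}\bar N+h^{-3}\bar N^3\big)\prec h^{-1/4}w_U .
\end{multline*}
The same bound holds with $\zeta t_B$ in place of $V_+(B)-V(B)$, and, for $N\le L$, with $K(B)$ or $\gamma$ in its place. The truncations are controlled by Lemma~\ref{lem:V}(iv).

By \eqref{e:tower}, $E'P_{k,j}(x)=E'P_{k,j+1}(x)=E'\wick{\ell_x^k}$ for $x\in\bar B$. The terms containing $\zeta$ add up to $-\zeta\sum_{B\subset\bar B}\Delta\tau_B$. By \eqref{e:Vplus}, the marked blocks therefore contribute
\begin{equation}\label{e:counter}
 -E\Big[J\sum_{B\subset\bar B}E'\Loc K(B)\Big].
\end{equation}

Suppose $\#U^*=0$. For $L\le N\le h$, the first bound of \eqref{e:contr} shows that \eqref{e:counter} is $\lesssim L^3\epsilon A^{-1}(N/Lh)^4$, as required. For $N\le L$, it combines with the components to give $E[J\sum_BE'(K(B)-\Loc K(B))]$. By the second bound of \eqref{e:contr}, this is
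\[
 \lesssim L^3L^{-4}\epsilon A^{-1}h^{-4}E(N'+N'^4)\lesssim L^{-1}\epsilon A^{-1}w_U .
\]

Suppose $\#U^*=1$. Then \eqref{e:counter} and the components with $\#B^*=0$ contribute $\prec\epsilon A^{-1}w_U$, by Lemma~\ref{lem:V}(iii) and \eqref{e:wmean}. This is at most $L^{-1}\epsilon^{1/2}A^{-1}w_U$ for small $\epsilon$. Further terms occur only if the pin $y$ is in $\bar B$. They sum to $E[J\,E'(\sum_{B:y\in B^*}K(B)-\gamma(y))]$, and Proposition~\ref{prop:loc}(ii) gives the required bound.

\smallskip\noindent\emph{Step 3: the absolute bound.} Step~1 used no cancellation. In Step~2, components and marked pins have $E|F_o|\prec\bar\epsilon A^{-1}w_U$. For a marked block, Lemma~\ref{lem:V}(iv) gives $E|F_o|\prec(N\wedge1)h^{-3}\bar N^{5/2}$ if $N\le h$, and $E|F_o|\prec h^{-1/4}$ otherwise. Both are $\prec h^{-1/6}\bar w(N)$. Thus $E|\tilde K(U)|$ obeys the weak bound.

\smallskip\noindent\emph{Step 4: pins that are not separated.} Let $k=\#U^*>0$. Call a component $Y$ pinned if $\#Y^*>0$. Bound the pinned components by their suprema $S_j^{\#Y^*}A^{-|Y|}$. As in Step~1, the product of the other factors has absolute mean at most $\prod t(o)$, with $\bar\epsilon=\epsilon$. The sets $Y^*$ are disjoint, so the total power of $S_j$ is at most $k$.

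Now use $(2A)^{|U|}\le2^{-|U|}\prod_o(4A)^{|\bar o|}$. The sum over the objects other than pinned components is at most $e^{M\epsilon|U|}\le2^{|U|}$. For each pin $y$, the sum of $(4A)^{|\bar o|}A^{-|Y|}$ over components with $y\in Y^*$ is at most $4\cdot13^3+1$, by \eqref{e:geom}. Hence $A^{|U|}E|\tilde K(U)|\le(10^4S_j)^k=S_{j+1}^k$. \qed

\subsection{The marginal coupling}

In this subsection there are no pins. The three-body part of $K$, per unit volume, is
\[
 \mathsf a(K)=\frac1{6L^{3j}}\sum_{Y\supset B}\frac1{|Y|}\pair{K(Y),1_3},
\]
where the sum is over connected regions. To bound it, take $\sigma$ in \eqref{e:pair} to be a tensor power of the equilibrium measure of $Y^{(7)}$. The capacity of this set is $\lesssim|Y|L^j$. Hence, for $F$ supported in $Y^*$,
\begin{equation}\label{e:cap}
 |\pair{F,1_3}|\lesssim(|Y|L^j)^3\sup E_{\Z^3}|F| ,
\end{equation}
with the supremum over at most three paths whose endpoints lie outside $Y^*$. For such paths every $\tau_B$ has bounded moments. In particular, $\mathsf a(K)=O(h^{-4})$ when $K$ is small.

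\begin{lemma}\label{lem:beta}
In Proposition~\ref{prop:step}, suppose also that $|g|,|\nu|\le h^{-7/2}$. Then
\[
 a_+-\mathsf a(K_+)=a-\mathsf a(K)-\beta_ja^2+O(h^{-13/2}),
\]
where $\beta_j$ depends only on $j,L$, and $\sum_{i<j}\beta_i=\beta j+O(1)$.
\end{lemma}

\begin{proof}
We have $\mathsf a(K_+)=\mathsf a(\tilde K)$. This is a sum over the families in \eqref{e:Ktilde}, with each class of translates counted once. For the paths in \eqref{e:cap}, Lemma~\ref{lem:V} shows that $\delta$, $V(B)$ and $V_+(B)$ are $O(h^{-3})$ in every $L^p$. Also, $K(Y)$ is $O(|Y|A^{-|Y|}h^{-4})$ in every $L^p$.

Use H\"older's inequality, with these bounds for at most three factors and \eqref{e:family} for the rest, and sum as in \eqref{e:nonlin}. Families with three or more marked blocks, or with a component and another object, contribute $O(h^{-7})$. Single components contribute $\mathsf a(K)+O(h^{-7})$, after $I_+$ is replaced by $1$.

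We expand the terms with one or two marked blocks to second order. By \eqref{e:pairwick}, the first order contributes $a_+-a$, up to negligible truncation errors. At second order, with error $O(h^{-13/2})$, we may drop $\zeta$ and replace $V,V_+$ by $a\sum P_{3,j}$ and $a\sum P_{3,j+1}$. With $\delta V=V_+-V$, the second-order terms belonging to $B$ are then
\begin{equation}\label{e:second}
 \sum_{B'}\big(\tfrac12\delta V(B)\,\delta V(B')-\delta V(B)\,V_+(B')\big),
\end{equation}
where $B'=B$ is included. Each of the two sums runs over a finite set which contains $B^{(2)}$. Since $E_{B^{(1)}}\delta V(B)=0$, blocks $B'$ outside $B^{(2)}$ have zero pairing, so both sums can be extended to all $B'$. The point reflection exchanging $0$ and $x$ shows that $P_{3,j}(0)P_{3,j+1}(x)$ and $P_{3,j+1}(0)P_{3,j}(x)$ have the same pairing with $1_3$. Thus \eqref{e:second} contributes $\beta_ja^2$, where
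\[
 \beta_j=\frac1{12}\sum_x\big(q_j(x)-q_{j+1}(x)\big),\qquad q_j(x)=\pair{P_{3,j}(0)P_{3,j}(x),1_3}.
\]

By \eqref{e:tower}, $q_j(x)=q_0(x)$ for $|x|_\infty>2L^j$. For the other $x$, we have $q_j(x)=O(L^{-3j})$, by \eqref{e:cap} and the pointwise bounds \eqref{e:point}--\eqref{e:nmom} below. Therefore
\[
 \sum_{i<j}\beta_i=\frac1{12}\sum_{|x|_\infty\le2L^j}q_0(x)+O(1).
\]
Let $x\ne0$ and $C=C(0,x)$, and let $s,t$ be the variables in the Wick generating functions at $0$ and $x$. By Kac's formula, each of the three paths contributes the sum over nonempty alternating sequences of these two sites, namely $(s+t+2stC)/(1-stC^2)$. The coefficient of $s^3t^3$ in its cube is $(36+8)C^3$. Hence $q_0(x)=36\cdot44\,C(0,x)^3$. Finally, $\sum_{|x|_\infty\le r}C(0,x)^3=(16\pi^2)^{-1}\log r+O(1)$, and $132/16=33/4$.
\end{proof}

\subsection{The flow: Proof of Proposition~\ref{prop:flow}}

\emph{The theta point.} Let $\Lambda=\operatorname{diag}(L,L^2)$ and $u_0=(g_0,\nu_0)\in\R^2$. We define a modified flow $(a_j,u_j,K_j)$. To obtain $a_{j+1}$ and $K_{j+1}$, we project $u_j$ onto the square $[-h_j^{-7/2},h_j^{-7/2}]^2$ and apply Proposition~\ref{prop:step}. We put $u_{j+1}=\Lambda(u_j-r_j)$, where $r_j=(\alpha_2,\alpha_1)$ is computed from $K_j$.

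As long as $|a_jh_j^3-1|\le\frac14$, Lemma~\ref{lem:beta} shows that $\tilde a_j=a_j-\mathsf a(K_j)$ obeys
\[
 \tilde a_{j+1}^{-1}=\tilde a_j^{-1}+\beta_j+O(h_j^{-1/2}).
\]
By induction, $\tilde a_j^{-1}=h_j^3+O(1+jh_0^{-1/2})$ and $|a_jh_j^3-1|\le\frac14$ for all $j$, if $a_0$ is small. Thus the modified flow is defined for all $j$, and $|r_j|\lesssim h_j^{-4}$.

The map $u_0\mapsto\sum_j\Lambda^{-j}r_j$ is bounded and continuous, so it has a fixed point by Brouwer's theorem. For this $u_0$,
\[
 u_j=\sum_{i\ge j}\Lambda^{j-i}r_i=O(h_j^{-4}).
\]
The projections are therefore never active, and we have a trajectory of the true flow.

\smallskip\noindent\emph{Dependence on $\mu$.} Define $z_j=L^{-2j}\nu_j'(0)$, which is real. Suppose that the assertions hold up to scale $j$. For $i\le j$, the coefficients $\alpha_k$ and $\gamma$ at scale $i$ are analytic and bounded by $h_i^{-4}$ on $|\mu|<\rho_i$. Cauchy's estimate gives $z_{j+1}=z_j(1+O(h_j^{-11/4}))$, and hence the bound on $\rho_{j+1}/\rho_j$.

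For $|\mu|<\rho_{j+1}$ we have $|\mu|/\rho_i\le(2L^{-2})^{j+1-i}$. Also $h_i^{-4}\le2^{j-i}h_j^{-4}$. Summing \eqref{e:Vplus}, we find that $a_{j+1}$ and $g_{j+1}$ differ from their values at $\mu=0$ by
\[
 \prec\sum_{i\le j}L^{j-i}(2L^{-2})^{j-i}h_i^{-4}\prec h_j^{-4}.
\]
Similarly, $\nu_{j+1}$ differs from its linear approximation by $\prec\sum_{i\le j}L^{2(j-i)}(2L^{-2})^{2(j-i)}h_i^{-4}\prec h_j^{-4}$. This gives \eqref{e:nuj} and membership of $\Dcal$ at scale $j+1$. In the same way, $\lambda_j$ differs from its value at $\mu=0$ by $O(h_j^{-4})$. That value converges at the stated rate, because $\sum_{i\ge j}h_i^{-4}\prec h_j^{-1}$. \qed

\section{The last scale and the proof of the theorem}\label{sec:last}

\subsection{The last scale: Proof of Proposition~\ref{prop:last}}

Pave $\Z^3$ by \emph{tiles}, which are cubes of side $20\xi$ made of $j$-blocks. In each tile without a pin, let $D$ and $D'$ be the concentric cubes of sides $10\xi$ and $2\xi$. Let $q_D$ be the probability under $E_D$ that $D'$ is visited. Let $R$ be the number of tiles visited by the paths, and $R'$ the number of cubes $D'$ visited. Resampling in the cubes $D$ does not change $R$.

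Given a region $X$, let $\mathsf E_X$ be the product of the $E_D$ over the tiles that contain no pin and do not meet $X^*$. We define
\begin{equation}\label{e:Phi}
 \Phi=\sum_X\EE\,\mathsf E_X\big[I(\Z^3\setminus X^+)K(X)\big].
\end{equation}
We will prove that, for some $\eta_0>0$,
\begin{equation}\label{e:master}
 \sum_X\EE\Big[e^{\eta_0R}\,\big|\mathsf E_X[I(\Z^3\setminus X^+)K(X)]\big|\Big]\prec S_j^3 .
\end{equation}
This gives analyticity, and it gives (ii) because $R\gtrsim\diam(\y)/\xi$. For real $V$ we have $I>0$, and \eqref{e:master} applied to $|K|$ gives (i).

\smallskip\noindent\emph{Step 1: many cubes $D'$ are visited.} There is an absolute $q_*>0$ such that
\begin{equation}\label{e:renewal}
 \EE\,e^{s(3q_*R-R')}\prec1\qquad(0\le s\le1).
\end{equation}
To prove this, follow the concatenated path. Start an epoch whenever it is in a tile for the first time and no epoch is in progress. End the epoch when the path leaves the $27$ tiles centred on that one. There are at least $R/27$ epochs, and at most $125(m+1)$ of them start within two tiles of a pin.

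During any other epoch, the path is a Doob transform of simple random walk by a function $C(\cdot,y_i)$ which varies by a bounded factor. Given the past, it therefore visits the cube $D'$ of the new tile with probability at least an absolute $p_0>0$. If $Z$ indicates this event, the conditional mean of $e^{s(p_0/2-Z)}$ is at most $1$. The product over these epochs is a supermartingale, and \eqref{e:renewal} follows with $q_*=p_0/162$.

\smallskip\noindent\emph{Step 2: decay from the mass.} Let $D''$ be the concentric cube of side $6\xi$. If $|F|\le1$ and $F$ is supported outside $D''$, then
\begin{equation}\label{e:osc}
 |E_D[Fe^{-\mu'\ell(D'')}]|\le1-cq_D .
\end{equation}
Indeed, order the strands, and let $x$ be the point at which the first strand to visit $D'$ enters it. Consider the piece of that strand from $x$ until it leaves the cube of radius $\xi$ about $x$. For simple random walk, the joint density of exit time and exit point is $\gtrsim\xi^{-4}$ for times in $[\xi^2,2\xi^2]$ and points in the middle half of a face. This follows from the one-dimensional estimates, as the coordinates are independent. By the Harnack inequality the same bound holds for the strand.

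Thus $P_D$ dominates $cq_D$ times a law under which the duration of this piece is uniform on $[\xi^2,2\xi^2]$ and independent of the rest of the paths. Since $\re\mu'\ge0$ and $|\mu'|\xi^2\ge c$, we have $|\int_1^2e^{-\mu'\xi^2t}dt|\le1-c$. This gives \eqref{e:osc}.

Let $1_B$ indicate that $B^{(1)}$ is visited. By Lemma~\ref{lem:V}(i) and the bound $\Theta(B)\le L^3h^{9/8}$,
\[
 |I(B)|\le\bar I(B):=\exp\big(h^{-2}1_B-\tfrac18W(B)\big).
\]
A tile has $O(h^{15/8})$ blocks, so the terms $h^{-2}$ add up to $O(h^{-1/8})$ per tile.

Call a tile without pins \emph{active} if $q_D\ge q_*$ and $E_D[W(D^{(1)})\wedge1]\le\eta$. We claim that, for a small $\eta$ depending on $L$, active tiles obey
\begin{equation}\label{e:active}
 |E_DI(D^{(1)})|\le e^{-\eta}E_D\bar I(D^{(1)}).
\end{equation}
By Lemma~\ref{lem:V}(i), replacing $I(D^{(1)})$ by $\exp(-(\nu+h^{-7/2})\Theta(D^{(1)}))$ changes the expectation by at most $M\eta+o(1)$. By Lemma~\ref{lem:V}(ii), every $B\subset D''$ in an active tile has $E_D\tau_B\le h$. By Lemma~\ref{lem:V}(iv), the truncation in $D''$ can then be removed at cost $o(1)$. Now \eqref{e:osc} bounds the left side of \eqref{e:active} by $1-cq_*+M\eta+o(1)$. The right side is at least $(1-\eta)^2$, and the claim follows.

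\smallskip\noindent\emph{Step 3: the sum over $X$.} Put $\hat W(B)=W(B)\wedge1$ and $u_B=\hat W(B)+h^{-2}1\{B^*\text{ is visited}\}$. In the first two cases of \eqref{e:small},
\begin{equation}\label{e:dom}
 \bar w(N(Y))\prec|Y|^3\,E_{Y^\circ}\sum_{B\subset Y}u_B .
\end{equation}
To see this, let $B$ maximise $N=E_{Y^\circ}\tau_B$. By Lemma~\ref{lem:pot}(ii) and the second moment method, $B$ is visited with probability $\gtrsim N\wedge1$. For large $N$, Lemma~\ref{lem:V}(ii) gives $E_{Y^\circ}\hat W(B)\gtrsim(N/h)^3\wedge1$. If there are pins, then $\#Y^*\le|Y|$ and $\sum_Bu_B\ge h^{-2}$. These facts give \eqref{e:dom}.

In \eqref{e:master}, apply \eqref{e:active} to the active tiles that miss $X^*$, use $|I|\le\bar I$ elsewhere, and remove $\mathsf E_X$. At most $8|X|$ tiles meet $X^*$, so we may omit them from $R$ at a cost $M^{|X|}$. All factors other than $K(X)$ are then supported outside $X^\circ$. We can therefore insert \eqref{e:dom} and remove the averages $E_{Y^\circ}$. At a further cost $M^{|X|}$, we restore the omitted tiles, the factors $e^{-\eta}$ for all active tiles, and the factors $e^{-\hat W(B)/8}$ for $B\subset X^+$.

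We now sum over $X$, rooting each component at the block which carries its factor $u_B$. For large $A$ the result is at most $\prod_B(1+M\epsilon^{1/4}u_B)$. If the pins are not separated, there is an additional factor $MS_j^3$ from the pinned components. Let $R_{\rm act}$ be the number of active tiles. For small $\epsilon$, the left side of \eqref{e:master} is
\begin{equation}\label{e:afterX}
 \prec S_j^3\,\EE\exp\Big((\eta_0+Mh^{-1/8})R-\eta R_{\rm act}-\tfrac1{16}\sum_B\hat W(B)\Big).
\end{equation}

Resample once more in all the cubes $D$, and put $s=\eta/20$. A tile with $q_D\ge q_*$ which is not active gives $E_D\exp(-\frac1{16}(W(D^{(1)})\wedge1))\le e^{-s}$. Thus every tile with $q_D\ge q_*$ gives a factor at most $e^{-s}$. On visited tiles use $1\{q_D\ge q_*\}\ge q_D-q_*$. By Jensen's inequality, $e^{-sq_D}\le E_De^{-s1\{D'\text{ is visited}\}}$. The expectation in \eqref{e:afterX} is therefore at most
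\[
 \EE\exp\big((\eta_0+Mh^{-1/8}+sq_*)R-sR'\big).
\]
With $\eta_0=sq_*$ and $h$ large, \eqref{e:renewal} proves \eqref{e:master}. By \eqref{e:osc} and \eqref{e:renewal}, we likewise have $\EE[e^{\eta_0R}|\mathsf E_\varnothing e^{-\mu'T}|]\prec1$.

\smallskip\noindent\emph{Step 4: proof of (iii).} Let $R_0=h^{1/48}$. For the terms with $X\ne\varnothing$, Step~3 gives the product $\prod_B(1+M\epsilon^{1/4}u_B)$ minus $1$. They are thus bounded by \eqref{e:afterX} with $\eta_0=0$ and with an extra factor $1\wedge\sum_Bu_B$. In this bound, in the term $X=\varnothing$, and in $\EE\,\mathsf E_\varnothing e^{-\mu'T}$, the event $R>R_0$ contributes $\prec e^{-\eta_0R_0}$.

On $R\le R_0$ we may remove $\mathsf E_\varnothing$, and $e^{Mh^{-1/8}R}\le2$. Only the $O(R_0^3h^{15/8})$ blocks within distance $MR_0\xi$ of $y_0$ can contribute. Summing over these,
\[
 |\Phi-\EE e^{-\mu'T}|\prec e^{-\eta_0R_0}+\sum_B\EE\big[u_B+|V(B)-\mu'\ell(B)|\big].
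\]
Since $\EE\tau_B\lesssim m$, Lemma~\ref{lem:V}(iii)--(iv) bounds each summand by $Mh^{-2}$. The total is $\prec h^{-1/16}$. Both $\Phi$ and $\EE e^{-\mu'T}$ obey the bound in (ii), and the geometric mean of the two estimates gives (iii). \qed

\subsection{The Laplace transform}

Fix a small $a=a_0$. From now on constants may depend on it. With $g_0,\nu_0$ from Proposition~\ref{prop:flow}, define $g_\theta$ and $\nu_\theta$ by
\[
 \mathsf v(\ell)=a\wick{\ell^3}+g_0\wick{\ell^2}+\nu_0\ell=a\ell^3+g_\theta\ell^2+\nu_\theta\ell .
\]
Let $G_\mu(\y)=C(\y)\,\EE\exp(-\sum_x\mathsf v(\ell_x)-\mu T)$. For $y_0=0$, this is the Laplace transform of the continuous nonnegative function
\begin{equation}\label{e:fT}
 f_T(\y)=e^{-\nu_\theta T}c_T\int_{0<t_1<\dots<t_{m-1}<T}\mathbf P_T\big(\omega(t_i)=y_i,\ 1\le i\le m\big)\,dt_1\cdots dt_{m-1},
\end{equation}
where $t_m=T$. For $j\ge1$, let
\[
 \Omega_j=\{\mu:\ L^{-3}\rho_j<|\mu|<\rho_j,\ \re\mu>-h_j^{-3}|\mu|\}.
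\]
By \eqref{e:nuj}, Proposition~\ref{prop:last} applies to $(V_j,K_j)$ on $\Omega_j$. We claim that
\begin{equation}\label{e:rep}
 G_\mu(\y)=C(\y)\,\Phi(V_j,K_j)\prod_i\lambda_j(y_i)\qquad(\mu\in\Omega_j).
\end{equation}

Take real $\mu\in\Omega_j\cap\Omega_{j+1}$ and integrate \eqref{e:step}. The activity $E_{U^\circ}|\tilde K(U)|$ is weakly small, so Proposition~\ref{prop:last}(i) justifies integration term by term. By \eqref{e:tower}, we may then replace each $\tilde K(U)$ by $K_+(U)$. The right sides of \eqref{e:rep} for $j$ and $j+1$ therefore agree on a real interval, and hence on the connected set $\Omega_j\cap\Omega_{j+1}$. The same argument for the first step proves \eqref{e:rep} for real $\mu\in\Omega_1$.

For $m\le2$, this continues $G_\mu$ analytically to $\Omega=\bigcup_j\Omega_j$. By Landau's theorem, the abscissa of convergence of the Laplace transform of a nonnegative function is a singularity. Hence the defining integral converges for $\re\mu>0$. By Proposition~\ref{prop:last}(ii) it is summable over $y_1$ when $m=1$. Thus $e^{-\nu_\theta T}c_T$ has a finite Laplace transform for $\re\mu>0$, and so does \eqref{e:fT} for every $m$. For $m\ge3$, \eqref{e:rep} consequently holds when $\re\mu>0$ and the pins are separated at scale $j$.

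The function $G_\mu$ is translation invariant. Apply \eqref{e:rep} and Proposition~\ref{prop:last}(iii), with real $\mu\in\Omega_j$, to the pins $y$ and $y+(20L^j,0,0)$. They have the same $\lambda_j$, and $\EE e^{-\mu'T}\to1$ as $j\to\infty$. It follows that $\lambda_\infty(y)$ is a constant $\lambda$ for end pins. Three equally spaced pins then show that it is a constant $\kappa$ for interior pins.

For $m=1,2$ and integers $p\ge0$, let
\[
 \chi_{m,p}(\mu)=\sum_{y_1,\dots,y_m}|y_1|^{2p}G_\mu(0,y_1,\dots,y_m).
\]
The corresponding sum of $C(\y)\EE e^{-\mu'T}=\prod_i(-\Delta+\mu')^{-1}(y_{i-1},y_i)$ is $(2p+1)!\,\mu'^{-p-m}(1+O(|\mu'|))$. By \eqref{e:S} and Proposition~\ref{prop:last}(ii), pins that are not separated contribute $O(L^{2j}\xi^{2(p+m-1)})$ to either sum. Since $|\mu'|$ is comparable to $\xi^{-2}$, Proposition~\ref{prop:last}(iii) gives
\[
 \chi_{m,p}(\mu)=(2p+1)!\,\lambda^2\kappa^{m-1}(z_j\mu)^{-p-m}\big(1+O(h_j^{-1/32})\big)\qquad(\mu\in\Omega_j).
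\]
By \eqref{e:fT}, $\chi_{2,0}=-\chi_{1,0}'$. Cauchy's estimate on a disc in $\Omega_j$ of radius comparable to $\rho_j$ therefore gives $z_j=\kappa(1+O(h_j^{-1/32}))$. As $h_j^3$ is comparable to $\log(1/|\mu|)$ on $\Omega_j$, we conclude that, uniformly in $\Omega$,
\begin{equation}\label{e:chi}
 \chi_{m,p}(\mu)=(2p+1)!\,A_\theta D_\theta^p\,\mu^{-p-m}\Big(1+O\big((\log|\mu|^{-1})^{-1/96}\big)\Big),
\end{equation}
where $A_\theta=\lambda^2/\kappa$ and $D_\theta=1/\kappa$.

For frequencies that are not small, no renormalisation is needed.

\begin{lemma}\label{lem:high}
Let $G'_\mu$ be the contribution to $G_\mu$ from paths with at least one jump. It extends analytically to $|\operatorname{Im}\mu|>\rho_1/4$, $-a^2<\re\mu<1$. There, for all $m$ and $p$,
\[
 \sum_{y_1,\dots,y_m}(1+\diam\y)^p\,|G'_\mu(\y)|=O(|\mu|^{-2}).
\]
\end{lemma}

\begin{proof}
Integrate over the holding times. A site with $k$ holding intervals gives the factor $\phi_k=E\,e^{-\mathsf v(\ell)-\mu\ell}$, where $\ell$ has the Gamma law with shape $k$ and rate $6$. We have $\mathsf v(\ell)-a^2\ell\ge\frac12a\ell^3-Ma$. Hence $|\phi_k|\le1-a$ for $k$ larger than some $k_0$ independent of $a$. For $k\le k_0$,
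\[
 |\phi_k|\le|1+\mu/6|^{-k}+Ma\le1-a ,
\]
since $\rho_1^2\ge ca^{5/6}$. Here $M,c$ are independent of $a$. An integration by parts also gives $|\phi_k|=O(|\mu|^{-1})$, uniformly in $k$.

A walk with $n\ge1$ jumps visits $r\ge2$ sites, so its weight is $O(|\mu|^{-2}(1-a)^r)$. The interior pins can be placed on it in at most $(n+1)^{m-1}$ ways, and $\diam\y\le n$. The probability that $r\le n^{1/3}$ is $O(e^{-cn^{1/3}})$, as the walk must then stay within distance $n^{1/3}$ of its start. The sum over $n$ therefore converges uniformly.
\end{proof}

\subsection{Fixed length: Proof of Theorem~\ref{thm:main}}

\emph{Proof of (i) and (ii).} The path without jumps makes an exponentially small contribution to \eqref{e:fT}, and a bounded contribution to \eqref{e:chi}, so we discard it. By Lemma~\ref{lem:high}, the inversion integral for $\chi_{m,p}$ then converges absolutely.

Deform its contour as follows. Use the arc of $|\mu|=1/T$ on which $\re\mu\ge-c|\mu|/\log T$. Continue along the two rays $\re\mu=-c|\mu|/\log T$ until $|\mu|=\rho_1/2$, and then along vertical half-lines. For small $c$, the arc and the rays lie in $\Omega$. The vertical parts contribute $O(e^{-cT/\log T})$. The main term in \eqref{e:chi} gives its residue, with a negligible error from extending the rays to infinity. The error term in \eqref{e:chi} gives
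\[
 O\Big(T^{p+m-1}(\log T)^{-1/96}\Big(1+\int_1^\infty e^{-cr/\log T}\frac{dr}r\Big)\Big),
\]
and the integral is $O(\log\log T)$. Hence, for $m=1,2$,
\begin{equation}\label{e:moments}
 \sum_{y_1,\dots,y_m}|y_1|^{2p}f_T(\y)=\frac{(2p+1)!}{(p+m-1)!}A_\theta D_\theta^pT^{p+m-1}\big(1+O((\log T)^{-1/100})\big).
\end{equation}
The case $m=1$ gives (i) and (ii).

\smallskip\noindent\emph{Proof of (iii).} Let $m\ge1$ be arbitrary, and let $y_i/\sqrt T\to x_i$, where $x_0=0,x_1,\dots,x_m$ are distinct. Invert along $\mu=(1+is)/T$. By Lemma~\ref{lem:high}, the part $|\mu|\ge\rho_1/2$ is smaller than every power of $1/T$.

On the remaining part, $\mu\in\Omega_j$ for some $j$ with $L^j$ comparable to $|\mu|^{-1/2}h_j^{-5/8}$. For large $T$ the pins are separated at all these scales. By Proposition~\ref{prop:last}(ii), $T^{m/2}|G_\mu(\y)|=O(e^{-c\sqrt{|s|}})$. For fixed $s$, Proposition~\ref{prop:last}(iii) and the local central limit theorem for simple random walk give
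\[
 T^{m/2}G_\mu(\y)\to A_\theta\prod_{i=1}^m\frac{\kappa\,e^{-|x_i-x_{i-1}|\sqrt{\kappa(1+is)}}}{4\pi|x_i-x_{i-1}|}.
\]
Each factor in the product is the Laplace transform of $p_t(x)=(4\pi D_\theta t)^{-3/2}e^{-|x|^2/4D_\theta t}$. By dominated convergence, with $t_0=0$ and $t_m=1$,
\begin{equation}\label{e:llt}
 T^{1+m/2}f_T(\y)\to A_\theta\int_{0<t_1<\dots<t_{m-1}<1}\prod_{i=1}^mp_{t_i-t_{i-1}}(x_i-x_{i-1})\,dt_1\cdots dt_{m-1}.
\end{equation}
For $m=1$, together with (i), this is (iii).

\smallskip\noindent\emph{Proof of (iv).} Let $\omega_T(s)=(D_\theta T)^{-1/2}\omega(sT)$. Let $s_1<\dots<s_n$ be the order statistics of $n$ independent uniform variables on $[0,1]$. By (i) and \eqref{e:llt} with $m=n+1$, the rescaled mass function of $(\omega_T(s_1),\dots,\omega_T(s_n),\omega_T(1))$ converges almost everywhere to the corresponding Brownian density. By Scheff\'e's lemma, this vector converges in law. By \eqref{e:moments} with $m=2$,
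\begin{equation}\label{e:ui}
 \limsup_{T\to\infty}\mathbf E_T\int_0^1|\omega_T(s)|^{2p}ds<\infty\qquad\text{for all }p,
\end{equation}
so its moments converge too. In particular, the mean of $\sum_{i<n}|\omega_T(s_{i+1})-\omega_T(s_i)|^2$ has a limit which is at most $6$. This mean equals
\[
 n(n-1)\int_{s<t}(1-t+s)^{n-2}\,\mathbf E_T|\omega_T(t)-\omega_T(s)|^2\,ds\,dt .
\]
The kernel is $\gtrsim n^2$ when $t-s\le1/n$. Let $\omega_T^{[n]}$ be obtained by averaging $\omega_T$ over consecutive intervals of length $1/n$. Then $\limsup_T\mathbf E_T\|\omega_T-\omega_T^{[n]}\|_2^2\lesssim1/n$. With \eqref{e:ui}, this proves tightness in $L^2$.

The joint law of the sampled values depends continuously on the law of the path in $L^2$. These joint laws also determine the law of the path. Indeed, for every $f\in L^2$, the step function $s\mapsto f(s_{\lceil ns\rceil})$ converges to $f$ in mean square. This is clear for continuous $f$, and it extends by density because sampling preserves the mean-square norm. Every subsequential limit of $\omega_T$ is therefore Brownian motion. Convergence in each $L^p$ follows from \eqref{e:ui} by interpolation. \qed

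\section{Estimates on local times}\label{sec:local}

\subsection{Single strands: Proof of Lemma~\ref{lem:pot}}

(i) Let $d$ be the $\ell^\infty$ distance from $x$ to $\{u,v\}\cup Y^c$, and let $Q$ be the cube of radius $\lfloor d/2\rfloor$ about $x$. Let $q$ be the probability that the walk from $u$ reaches $Q$ before leaving $Y$. The strong Markov property and the Harnack inequality give
\[
 C_Y(u,x)\lesssim\frac q{1+d},\qquad C_Y(u,v)\ge q\min_QC_Y(\cdot,v)\gtrsim q\,C_Y(x,v).
\]
This proves the first bound. The second holds because $H_Y(x,x')$ is the mean of $C(\cdot,x)$ at the exit point from $Y$ of the walk started at $x'$.

(ii) By (i), $\sum_{x\in B}n^Y_{u,v}(x)\le M_2L^{2j}$ for all $u,v$, with $M_2$ absolute. Kac's formula states that
\[
 \int\ell(B)^p\,d\pi^Y_{u,v}=p!\sum_{x_1,\dots,x_p\in B}C_Y(u,x_1)C_Y(x_1,x_2)\cdots C_Y(x_p,v).
\]
Summing successively over $x_p,\dots,x_2$ gives $E_Y\tau^p\le p!\,M_2^{p-1}E_Y\tau$. The strands are independent under $E_Y$, so Rosenthal's inequality gives the bound for $\tau_B$.

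(iii) For a strand with no pinned end in $\bar B^{(k+1)}$, the function $n^Y_{u,v}$ is a product of two nonnegative functions which are harmonic in the interior of that cube. By the Harnack inequality its values on $\bar B^{(k)}$ are comparable. This gives the factor $L^{-3}L^2=L^{-1}$. Each other strand contributes $\lesssim1$ to $E_Y\tau_B$ and $E_Y\tau_{\bar B}$, by (ii). \qed

\subsection{Stability and fluctuations: Proof of Lemma~\ref{lem:V}}

Fix $x\in B$. Write $n,P_k,Q$ for $n_i(x),P_{k,i}(x),Q_i(x)$, where $i$ is $j$ or $j+1$. Put
\[
 b_0=ML^{-j},\qquad b=b_0+M\sum_{y_l\in B^*}(1+|x-y_l|)^{-1},
\]
so that $\sum_{x\in B}b\prec L^{2j}$ and $\sum_{x\in B}b^2\prec L^j$. By Lemma~\ref{lem:pot}(i), $H_Q(x,x)\le b_0$. The mean local time of a strand in $Q$ is at most $b_0$ if it is free, and at most $b$ if it is pinned. By our convention, at most two pinned strands enter $P_k$. For the free strands alone, $n^3-3b_0n^2\le6e_3\le n^3$. Hence \eqref{e:wick} gives
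\begin{equation}\label{e:point}
\begin{gathered}
 P_3\ge n^3-ML^{-j}(n+b)^2,\qquad|P_2|\prec(n+b)^2,\\
 |P_3-n^3|+L^{-j}|P_2|\prec b\,(n+b_0)(n+b).
\end{gathered}
\end{equation}
When $\#B^*=0$, the last bound improves to $b_0n(n+b_0)$. At scale $0$ these bounds are immediate.

For (i), use $ML^{-j}(n+b)^2\le\frac1{10}n^3+M'L^{-j}b^2$ in \eqref{e:point} and sum over $x$. For the bound on $I$, the mass term is $O(h^{-5/4}h^{9/8})$ at positive scales. At scale $0$ we use $h^{-5/4}\ell-\frac18h^{-3}\ell^3\prec h^{-3/8}$.

Under $E_Y$, the variable $L^jn$ is a sum of independent nonnegative contributions $Z_l$ from the strands in $Y$. By the Harnack inequality in $Q$, we have $Z_l\prec L^{-2j}E_Q\ell^{(l)}(B^{(1)})$, where $\ell^{(l)}$ is the local time of strand $l$. At scale $0$ this holds without $E_Q$. Jensen's inequality, Lemma~\ref{lem:pot}(ii), and the Harnack inequality in $B^{(2)}$ then give $\sum_lE_YZ_l^p\prec N$ for all $p\ge1$. By Rosenthal's inequality,
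\begin{equation}\label{e:nmom}
 E_Y(L^jn)^p\prec N+N^p,\qquad E_Y|L^j(n-E_Yn)|^p\prec\bar N^{p/2}.
\end{equation}
Moreover, $E_Yn=E_Y\ell_x+O(b)$ at both scales, by \eqref{e:tower}.

It follows that $L^{-2j}\sum_{x\in B}n-N$ has $L^p$ norm $\prec\bar N^{1/2}$. By convexity,
\[
 W(B)\ge h^{-3}\Big(L^{-2j}\sum_{x\in B}n\Big)^3,
\]
and Markov's inequality gives (ii). Item (iii) follows from \eqref{e:point}, \eqref{e:nmom} and Minkowski's inequality. When $N<1$ there are no pins, and we use the improved form of \eqref{e:point}.

For (iv), first let $N\le h$. By Lemma~\ref{lem:pot}(ii), for every $q$,
\[
 E_Y\big[\tau_B^p;\ \tau_B>h^{9/8}\big]\le h^{-9q/8}E_Y\tau_B^{p+q}\prec(N\wedge1)h^{p-q/8},
\]
which is the truncation estimate. For $N\le1$, the bound on $V_+-V$ now follows from (iii) and \eqref{e:Vplus}.

For $N\ge1$, \eqref{e:nmom} gives $\|n_j(x)-n_{j+1}(x)\|_p\prec L^{-j}N^{1/2}+b$, with norms taken under $E_Y$. Hence $\sum_{x\in B}(n_j^3-n_{j+1}^3)$ has norm $\prec N^{5/2}$. The error terms in \eqref{e:point} have total norm $\prec N^2$. The change of coupling constants contributes $O(h^{-4}N^3)$ to $V_+(B)-V(B)$. The mass terms otherwise differ only through truncation. Thus
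\[
 \|V_+(B)-V(B)\|_p\prec
 \begin{cases}h^{-3}N^{5/2}&(1\le N\le h),\\ h^{-1/4}(N/h)^3&(N\ge h),\end{cases}
\]
where in the second case we bounded each mass term by $Mh^{-5/4}N$.

Finally, $|I-I_+|\le|V-V_+|\max\{|I|,|I_+|\}$. For $N\le h$ this gives $E_Y|I(B)-I_+(B)|^2\prec h^{-1}w(N)$. For $N\ge h$, items (i) and (ii) give $\|I(B)\|_4+\|I_+(B)\|_4\prec(h/N)^3$, and H\"older's inequality gives $E_Y|I(B)-I_+(B)|^2\prec h^{-1/2}$. \qed

\end{document}
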